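\documentclass[10pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[mathscr]{eucal}
\usepackage{hyperref}

\newtheorem{theorem}{THEOREM}[section]
\newtheorem{corollary}[theorem]{COROLLARY}
\newtheorem{proposition}[theorem]{PROPOSITION}
\newtheorem{lemma}[theorem]{LEMMA}
\newtheorem*{theorem*}{THEOREM}
\newtheorem*{thmA}{THEOREM \ref{canonical}}
\newtheorem*{thmB}{THEOREM \ref{main}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{DEFINITION}
\newtheorem{construction}[theorem]{CONSTRUCTION}
\newtheorem{machinery}[theorem]{MACHINERY}
\newtheorem{example}[theorem]{EXAMPLE}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}

\def\As{\mathscr A}
\def\Fs{\mathscr F}
\def\Ks{\mathscr K}
\def\sc{\mathfrak s}
\def\e{\varepsilon}
\def\phi{\varphi}
\def\Bd{\partial}
\def\cl{\operatorname{cl}}
\def\Int{\operatorname{Int}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

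\begin{document}
\setcounter{section}{-1}

\title[A Markov theorem for closed $4$-manifolds]
{Isolated critical points of mappings to $S^2$ and a Markov theorem for closed $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction; statement of results}

A relation among Dehn twists on a compact surface $P$ with boundary determines a closed smooth $4$-manifold. More generally, call a \emph{relator} any factorization $w$ of the identity of $P$ into monodromies of classical fibered links whose fiber surfaces lie in $P$. It determines a closed oriented $4$-manifold $X(w)$, a link $B\subset X(w)$, and a mapping $f\colon X(w)\setminus B\to S^2$ with regular fiber $\Int P$ and one isolated critical point for each factor. The field of kernels of $Df$ gives a $\mathrm{spin}^c$ structure $\sc(w)$.

\begin{theorem*}
The assignment $w\mapsto (X(w),\sc(w))$ is a bijection from relators, modulo Hurwitz moves, unfoldings, and stabilizations, to closed connected oriented smooth $\mathrm{spin}^c$ $4$-manifolds, modulo diffeomorphism.
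\end{theorem*}

Hurwitz moves do not change $f$. An unfolding, in the sense of Neumann and Rudolph \cite{NR}, splits one critical point into several. Only a stabilization changes the fiber: it adds a band to $P$ and inserts $\tau_a\tau_a^{-1}$ in $w$, where the curve $a$ runs once over the band. Thus it creates two critical points, whose links are the two Hopf links. There is no hypothesis on the fundamental group or the intersection form, and no connected summands are added to the manifold.

Rudolph \cite{R} attached plane fields to a fibered link, and extracted from them the integers $\lambda$ and $\rho$. Giroux and Goodman \cite{GG} proved Harer's conjecture by showing that the $\mathrm{spin}^c$ structure of the plane field classifies the open books of a $3$-manifold up to Hopf plumbing. The theorem is the corresponding statement one dimension higher. In form it resembles Kamada's Markov theorem for surface braids \cite{K}, and the stable uniqueness of trisections \cite{GK2}.

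That every closed oriented $4$-manifold is some $X(w)$ is essentially due to Etnyre and Fuller \cite{EF}, who built on work of Harer; cf.\ also \cite{B}. As for uniqueness, the closest result known to me is that of Apostolakis, Piergallini, and Zuddas \cite{APZ}. They give a complete set of moves for achiral Lefschetz fibrations over the disk, with total spaces considered as $2$-handlebodies up to $2$-equivalence. The new difficulty in the closed case lies in the $3$-handles. One closes up a fibration over the disk by choosing a sequence of Hopf plumbings of its boundary, and the result appears to depend on the sequence. Gay and Kirby, asking for a uniqueness theorem for their broken fibrations, singled out the uniqueness of such sequences as a critical ingredient \cite[Question 7.1]{GK}.

The definitions are in \S\ref{s1}. In \S\ref{s2}, I associate to an open book $A$ a set $\Fs(A)$ of classes of fillings, and show that a Hopf plumbing induces a bijection of these sets. In \S\ref{s3} the difficulty just described is overcome.

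\begin{thmA}
To each open book $A$ on a connected sum of copies of $S^1\times S^2$, with vanishing Euler class, one can assign a class $\cl(A)\in\Fs(A)$ which is preserved by diffeomorphisms and Hopf plumbings, and is the class of the empty word when the monodromy is trivial.
\end{thmA}

The classification is deduced in \S\ref{s4}, in a form which mentions only Dehn twists. Unfoldings then reduce to \emph{replumbing}: one exchanges two ways of building the same fiber surface in $S^3$ from Hopf bands.

\begin{thmB}
Relators in Dehn twists, modulo Hurwitz moves, replumbing, and stabilization, correspond bijectively to closed connected oriented smooth $\mathrm{spin}^c$ $4$-manifolds, modulo diffeomorphism.
\end{thmB}

The proofs use Eliashberg's classification of overtwisted contact structures and two relative forms of Giroux's correspondence, all stated in \ref{cited}. Examples are in \S\ref{s5}. They include the global form of the splitting $\lambda+\rho=\mu$, and a statement about mapping class groups equivalent to the smooth $4$-dimensional Poincar\'e conjecture. I do not know whether replumbing is a consequence of the other two moves.

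\section{Words and relators; the manifold $X(w)$ and the moves}\label{s1}

Manifolds are smooth and oriented, and diffeomorphisms preserve orientation. A \emph{page} is a compact connected surface with non-empty boundary. Mapping classes fix the boundary, and are extended by the identity to larger pages. An (abstract) \emph{open book} is a page $P$ with a mapping class $\psi$. Its \emph{plane field} is the field $T^+$ of \cite{R}, which is tangent to the pages away from the binding and homotopic to the supported contact structure. Its \emph{Euler class} is that of the plane field.

An \emph{enlargement} of $P$ is a page $P\cup E$, where the compact surface $E$ is glued to $P$ along finitely many intervals of $\Bd P$, the \emph{feet} of $E$. If $E$ is a single band $b$, I write $P+b$.

\begin{definition}
A \emph{letter} on $P$ is an open book $(Q,\phi)$ on $S^3$, with $Q$ embedded in $P$ (up to isotopy) so that $P$ is an enlargement of $Q$. A \emph{word} $u$ is a finite sequence of letters. Its \emph{value} $|u|$ is the product of their monodromies, and $u$ is a \emph{relator} if $|u|=1$. The word $u^{-1}$ is got by reversing the order and inverting the monodromies.

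If $c\subset P$ is a simple closed curve, non-zero in $H_1(P)$, and $\e=\pm1$, then $c^\e$ denotes the letter consisting of an annulus about $c$ and the Dehn twist $\tau_c^\e$. A \emph{twist word} is a word in such letters.
\end{definition}

\begin{construction}\label{X}
A fibered link $(Q,\phi)$ is the link of an isolated critical point, namely that of the cone on its open-book structure \cite[3.5]{R}. This gives a mapping $D^4\to D^2$ with regular fiber $Q$, which extends trivially to one with fiber $P$. Gluing these mappings in a row, one for each letter of $u$, gives $f\colon W(P,u)\to D^2$. The boundary of $W(P,u)$ carries the open book $(P,|u|)$. For a twist word $c_1^{\e_1}\cdots c_n^{\e_n}$, the manifold $W(P,u)$ is $P\times D^2$ with $2$-handles attached along the $c_i$, in successive pages, with framings $-\e_i$ relative to the pages \cite[\S8.2]{GS}.

If $w$ is a relator, put $X(w)=W(P,w)\cup-(P\times D^2)$. Away from the critical points, the splitting $\ker Df\oplus f^*TD^2$ makes $W(P,w)$ almost complex. The resulting $\mathrm{spin}^c$ structure extends uniquely over the critical points. Its Chern class vanishes on the boundary, so it extends uniquely over the $1$-handlebody $P\times D^2$. The extension is $\sc(w)$. Note that $X(uv^{-1})=W(P,u)\cup-W(P,v)$ when $|u|=|v|$.
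\end{construction}

A curve $a\subset P+b$ which crosses the cocore of $b$ once is a \emph{Hopf curve} for $b$. Then $(P+b,\psi\tau_a^\e)$ is the \emph{Hopf plumbing} of $(P,\psi)$ along the arc $a\cap P$. Let bands $b_1,\dots,b_r$ be attached successively to $P$, and let $a_i\subset P+b_1+\dots+b_i$ be a Hopf curve for $b_i$. A word in which each $a_i$ occurs once, with either sign, is a \emph{Hopf word over $P$}. (The Hurwitz moves below bring it to a Hopf word whose letters are in the order of the bands.) The $2$-handles of a Hopf word cancel the $1$-handles $b_i\times D^2$. A Hopf word over a disk is a \emph{plumbing word}; its $4$-manifold is $D^4$.

\begin{definition}
The \emph{moves} on words are the following and their inverses.
\begin{itemize}
\item[(H)] \emph{Hurwitz move.} Replace consecutive letters $x\,y$ by $|x|(y)\,x$. On relators, also allow transport by a diffeomorphism of pages.
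\item[(S)] \emph{Stabilization.} Replace $uv$ on $P$ by $u\,a\,a^{-1}v$ on $P+b$, where $a$ is a Hopf curve for $b$.
\item[(U)] \emph{Unfolding.} Replace a letter $(Q,\phi)$ by a word $u$ on $Q$ with $|u|=\phi$ and $W(Q,u)\cong D^4$.
\item[(R)] \emph{Replumbing.} Replace $u\,k\,v$ by $u\,k'\,v$, where $P$ is an enlargement of $Q$, and $k,k'$ are plumbing words on $Q$ with the same value.
\end{itemize}
On twist words, $\sim$ denotes the equivalence generated by (H), (S), and (R).
\end{definition}

Hurwitz moves give $u\,x\sim|u|(x)\,u$, $\ x\,u\sim u\,|u|^{-1}(x)$, and $|u|(u)\sim u$. If curves $c,d$ cross once, then
\begin{equation}\tag{$*$}\label{braid}
\tau_c^\e(d)=\tau_d^{-\e}(c).
\end{equation}

A closed surface in a $3$-manifold with an open book will be called \emph{tidy} if it is transverse to the binding, the angle function $\theta$ restricts to a Morse function on it with distinct critical values, and no leaf of the foliation cut out by the pages is a circle. In particular that foliation has no centers. Tidiness is an open condition.

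\begin{machinery}\label{cited}
The following results are used without proof.

(A) \cite{GG}. Two open books on a closed $3$-manifold whose plane fields define the same $\mathrm{spin}^c$ structure become isotopic after Hopf plumbings. A Hopf plumbing can be performed within an arbitrarily small ball about its arc. Connected sum with the negative Hopf link makes the contact structure overtwisted, and changes the plane field, within a ball, by a generator of $\pi_3(S^2)$.

(B) \cite{E}. On a compact connected $3$-manifold, a plane field which is contact near the boundary is homotopic, relative to the boundary, to a contact structure overtwisted in the interior. This structure is unique up to isotopy relative to the boundary.

(C) (Giroux \cite{Gi}; see \cite[\S2]{LOSS} for knots and \cite[\S4]{Ca} for links.) In a closed contact $3$-manifold, every Legendrian graph lies, with its ribbon, in a page of a supporting open book. Disjoint curves in a page, independent in its homology, form a Legendrian link for a supported contact structure, with the page framing as contact framing. Suppose two supporting open books contain the same Legendrian link in this way. Then they become isotopic, by an isotopy preserving the link, after positive Hopf plumbings which leave it in a page.

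(D) (Licata and V\'ertesi \cite{LV}, building on \cite{HKM}.) The restriction of an open book to a compact region with tidy boundary is a \emph{foliated open book}. It supports a contact structure, whose characteristic foliation on the boundary agrees, in the sense of \cite{LV}, with the foliation by pages. Every contact manifold whose characteristic foliation so agrees with a tidy foliation is supported by a foliated open book inducing that foliation. Two foliated open books which induce the same foliation and support the same contact structure are related by positive Hopf plumbings and deplumbings in the interior. (See \cite{BHH} for a detailed proof of the correspondence underlying (A), (C), and (D).)

(E) Every diffeomorphism of the boundary of a $4$-dimensional $1$-handlebody extends over it \cite{Ce,LP}. Two handle decompositions of a closed connected $4$-manifold, each with one $0$-handle and one $4$-handle, are related by isotopy, handle slides, and births and deaths of pairs of indices $(1,2)$ and $(2,3)$ (Cerf; see \cite[\S4.2, \S5.1]{GS}).
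\end{machinery}

\begin{lemma}\label{invariance}
The moves do not change $(X(w),\sc(w))$.
\end{lemma}

\begin{proof}
(H) does not change the mapping. (U) and (R) change it only in a $4$-ball, so they change neither $X$, by (E), nor $\sc$. For (S), move $aa^{-1}$ to the end of the word. Then $X(waa^{-1})$ is the union of $W(P+b,wa)$, which is $W(P,w)$ with a collar, and the $1$-handlebody $-W(P+b,a)$. Apply (E), and recall that $\sc$ is determined by its restriction to $W(P,w)$.
\end{proof}

\begin{lemma}\label{reduce}
The move \emph{(R)} is a composite of moves \emph{(U)}. Every relator can be changed to a twist relator by \emph{(S)} and \emph{(U)}.
\end{lemma}

\begin{proof}
Both $k$ and $k'$ are unfoldings of $(Q,|k|)$. Given any letter $(Q,\phi)$, (A) provides a Hopf word $m$ over $Q$, on a page $Q^+$, and a plumbing word $k$ on $Q^+$ with $\phi|m|=|k|$. Since $P$ is an enlargement of $Q$, the new bands can be attached to $P$. Insert $mm^{-1}$ after the letter, by (S). Fold $(Q,\phi)\,m$ into the letter $(Q^+,\phi|m|)$, and unfold that into $k$.
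\end{proof}

From here until \ref{general}, all words are twist words.

\section{Fillings of an open book; the effect of Hopf plumbing}\label{s2}

\begin{definition}
A \emph{filling} of the open book $(P,\psi)$ is a word $u$ on an enlargement $P\cup E$, with $|u|=\psi$. Given fillings $U=(P\cup E,u)$ and $V=(P\cup E',v)$, slide the feet of $E$ along $\Bd P$ until they miss those of $E'$. Then $\pair UV$ is the $\sim$-class of the relator $uv^{-1}$ on $P\cup E\cup E'$.
\end{definition}

The next two proofs use the following observation. Let $\Gamma$ be a graph in a page. Suppose a curve $c$ meets $\Gamma$ exactly in a segment $J$ of an edge, and leaves that edge on opposite sides at the two ends of $J$. Then, for one sign $\eta$, the twist $\tau_c^\eta$ \emph{switches} $\Gamma$: it replaces $J$ by the rest of $c$. Reversing both sides reverses $\eta$.

\begin{lemma}\label{feet}
$\pair UV$ does not depend on how the feet are slid.
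\end{lemma}

\begin{proof}
It suffices to move a foot $e$ of $E$ past an adjacent foot $e'$ of $E'$. Take $\psi$ to be the identity on a collar of $\Bd P$. Let $\Gamma$ be a spine of $P\cup E$ which crosses the collar once at each foot of $E$ and nowhere else. Near $e$, the surface $E$ is a narrow neck. Attach a band from the point of $\Bd P$ just beyond $e'$ to the side of this neck which faces \emph{away} from $e'$. Let $c$ run from the collar up the neck, over the new band, and back along the collar. Then $\psi(c)=c$, and some $\tau_c^\eta$ switches $\Gamma$ from the foot $e$ to the new band.

Put $u'=\tau_c^\eta(u)$. Since $|u'|=\tau_c^\eta\psi\tau_c^{-\eta}=\psi$ fixes $c$,
\[
uv^{-1}\sim c^{-\eta}c^{\eta}\,u\,v^{-1}\sim c^{-\eta}u'\,c^{\eta}\,v^{-1}\sim c^{-\eta}c^{\eta}\,u'\,v^{-1}.
\]
The arc $e$ is crossed once by $c$, and not at all by $u'$ or $v$. Cut along it and delete $c^{-\eta}c^\eta$. What remains is $uv^{-1}$ with the two feet interchanged.
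\end{proof}

\begin{definition}
Fillings $U,U'$ of $A$ are in the same \emph{class} if $\pair UV=\pair{U'}V$ for every filling $V$. The set of classes is $\Fs(A)$.
\end{definition}

The moves are symmetric under inversion of words, so $\pair UV$ depends only on the classes of $U$ and $V$. The class of a filling is unchanged by (H), (S), (R), and sliding of feet. Hence isotopic diffeomorphisms of open books induce the same bijection of the sets $\Fs$. Also $\psi$ acts trivially on $\Fs(P,\psi)$, because $|u|(u)\sim u$. If $x$ is a word on $P$, then appending $x$ is a well-defined map $\Fs(P,\psi)\to\Fs(P,\psi|x|)$, because $\pair{Ux}V=\pair U{Vx^{-1}}$.

\begin{proposition}\label{up}
Let $a$ be a Hopf curve for $b$. Then $(P\cup E,u)\mapsto((P+b)\cup E,\,ua^\e)$ induces a bijection $\Fs(P,\psi)\to\Fs(P+b,\psi\tau_a^\e)$.
\end{proposition}

\begin{proof}
Write $Ua^\e$ for the image of $U$. A filling $V=((P+b)\cup E',v)$ of the plumbed open book gives a filling $Va^{-\e}=(P\cup(b\cup E'),\,va^{-\e})$ of $(P,\psi)$, and
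\[
\pair{Ua^\e}V=\pair U{Va^{-\e}},
\]
both sides being the class of $ua^\e v^{-1}$. So, by \ref{feet}, both operations are well defined on classes. By (S), $Ua^\e a^{-\e}$ is in the class of $U$.

For the other composite, slide the feet of $E'$ away from $b$. We must plumb $Va^{-\e}$ with a second band $b'$, whose feet are next to those of $b$. The result is $va^{-\e}a'^{\,\e}$, where $a'$ is the copy of $a$ over $b'$. Let $c$ run out over $b$ and back over $b'$, and otherwise lie in the collar. Each foot of $b'$ may be put on either side of the foot of $b$. Choose the sides so that $\tau_c^\e$ switches from $b$ to $b'$. Then $a'=\tau_c^\e(a)$, and $v'=\tau_c^\e(v)$ is the copy of $V$ on $(P+b')\cup E'$. By \eqref{braid},
\[
|v|^{-1}(c)=\tau_a^{-\e}(c)=a',\qquad \tau_{a'}^{\e}(c)=a .
\]
Therefore, stabilizing $v'$ with the band $b$,
\[
v'\sim v'c^\e c^{-\e}\sim c^\e\,v\,c^{-\e}\sim v\,a'^{\,\e}c^{-\e}\sim v\,a^{-\e}a'^{\,\e}.\qedhere
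\]
\end{proof}

\begin{construction}
Let $\As$ be an open book embedded in a closed $3$-manifold. A flow transverse to the pages identifies them, uniquely up to isotopy and powers of the monodromy. So there is a well-defined set $\Fs(\As)$, natural for diffeomorphisms. By \ref{up}, a Hopf plumbing along an arc in any page induces a bijection of these sets. (The new filling may be read just before or just after that page, since $a^\e u\sim\tau_a^\e(ua^\e)$.)

A \emph{path} is a finite sequence of isotopies, Hopf plumbings, and deplumbings. Composing the bijections and their inverses defines \emph{transport} along a path.
\end{construction}

\begin{lemma}\label{commute}
Transports along two paths with disjoint supports commute.
\end{lemma}

\begin{proof}
It suffices to treat paths of one step. For an isotopy this is naturality, and a deplumbing is the inverse of a plumbing. So consider two plumbings, and carry their arcs to a common page. In one order we get $u\,a_1^{\e_1}a_2^{\e_2}$. In the other order, the first arc must be carried past the second twist, and we get $u\,a_2^{\e_2}\,(\tau_{a_2}^{-\e_2}a_1)^{\e_1}$. These differ by a Hurwitz move.
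\end{proof}

\section{Sphere systems; the canonical filling}\label{s3}

Call an open book \emph{closable} if its manifold is a connected sum of $n\ge0$ copies of $S^1\times S^2$ and its Euler class is zero. I begin with $n=0$. This is the only place where replumbing is needed.

\begin{lemma}\label{sphere}
There are classes $\cl(A)\in\Fs(A)$, for all open books $A$ on $S^3$, which are preserved by diffeomorphisms and Hopf plumbings, and such that $\cl(Q,|k|)=[k]$ for every plumbing word $k$.
\end{lemma}

\begin{proof}
Let $A=(P,\psi)$. By (A), there are a Hopf word $m$ over $P$ and a plumbing word $k$ with $\psi|m|=|k|$. By \ref{up} there is a unique class $U$ with $Um=[k]$. Let $m',k',U'$ be another choice. Attach both sets of bands to $P$, with disjoint feet. Then $mm'\sim m'\tilde m$ by Hurwitz moves, where $\tilde m=|m'|^{-1}(m)$ is a Hopf word over the page of $m'$. So
\[
Umm'=[km'],\qquad U'mm'=[k'\tilde m].
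\]
These are plumbing words on one page, with one value. Their classes agree by (R), so $U=U'$. Put $\cl(A)=U$. The stated properties follow from the freedom in the choice of $m$.
\end{proof}

A \emph{system} in $Y=\#_nS^1\times S^2$ is a finite union of disjoint spheres which cuts $Y$ into punctured $3$-spheres. A sphere is \emph{standard} for an open book if it meets every page transversely in a single arc.

\begin{construction}\label{split}
Let $\Sigma$ be a system of spheres standard for $\As$. The arcs cut the page $P$ into pages $P_1,\dots,P_r$, and $\psi=\psi_1\cdots\psi_r$, where each $A_j=(P_j,\psi_j)$ is an open book on $S^3$. Fillings $U_j$ of the $A_j$, with feet away from the arcs, combine to give a filling $U_1\cdots U_r$ of $\As$. Its class depends only on the classes of the $U_j$. Indeed, $P$ is an enlargement of $P_1$, so
\[
\pair{U_1\cdots U_r}V=\pair{U_1}{VU_r^{-1}\cdots U_2^{-1}};
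\]
and the $U_j$ commute with one another. Define
\[
\cl(\As,\Sigma)=\cl(A_1)\cdots\cl(A_r).
\]
This class has two properties.

(1) \emph{It is preserved by transport along paths supported in $Y\setminus\Sigma$.} Each step of such a path takes place in one $A_j$, where \ref{sphere} applies.

(2) \emph{It is unchanged when another standard sphere is added to $\Sigma$.} We need $\cl(A\#A')=\cl(A)\cl(A')$ for open books on $S^3$. After Hopf plumbings of the two summands, this holds because a product of plumbing words is a plumbing word on the boundary connected sum.
\end{construction}

An open book need not have any essential standard spheres. The point of the next lemma is that they can be created \emph{locally}.

\begin{lemma}\label{local}
Let $\As$ be closable, and let $C\cong S^2\times[-1,1]$ be a region with tidy boundary. There is a path, supported in $\Int C$, from $\As$ to an open book for which some sphere in $\Int C$, parallel to the boundary, is standard.
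\end{lemma}

\begin{proof}
Form the connected sum with a negative Hopf link inside $C$. The restriction to $C$ now supports an overtwisted contact structure $\xi$. The Euler class of $\xi$ vanishes on $S^2\times0$. So $\xi$ is homotopic, relative to $\Bd C$, to a plane field which near $S^2\times 0$ is the standard contact structure near a round sphere. Apply the existence part of (B) to each half of $C$, and the uniqueness part to $C$. This shows that $(C,\xi)$ is the connected sum of two contact balls.

By (D), each ball is supported by a foliated open book which induces the given foliation on its boundary. The connected sum of these, formed at points of the bindings, supports $\xi$ and has a standard sphere. By (D) again, it is reached from the given foliated open book by plumbings and deplumbings in $\Int C$.
\end{proof}

\begin{machinery}\label{finger}
I recall the finger move of braid and open book foliations; cf.\ \cite[\S2]{IK}. A \emph{tether} is an embedded arc in a page with one end on the binding. If a tether crosses a surface transversely, push the surface along the tether and across the binding. That is, tube the surface to a small sphere about the end of the tether, using a tube whose range of values of $\theta$ widens toward the binding.

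This creates two intersections with the binding and two saddles. Every leaf which met the base of the tube is diverted to the binding. The other new leaves are short arcs on the small sphere. So no center and no circle leaf is created, and a tidy surface stays tidy. If instead the free end of the tether is a center, the same move absorbs that center, and creates two intersections with the binding and one saddle.

When a tether meets several sheets, of one surface or of several, use nested tubes, beginning with the sheet nearest the binding. Disjoint surfaces then remain disjoint, and they all end up disjoint from the tether.
\end{machinery}

\begin{lemma}\label{chain}
Every open book on $Y$ has a tidy system. Any two tidy systems are joined by a finite chain of tidy systems in which consecutive ones are disjoint.
\end{lemma}

\begin{proof}
First disregard tidiness. Let $\Sigma$ and $\Sigma'$ be transverse systems which meet. Take a disk in $\Sigma'$ bounded by an innermost circle of intersection, lying on the sphere $\sigma\subset\Sigma$. Surgery on $\sigma$ along the disk gives spheres $\sigma_1,\sigma_2$, which with $\sigma$ bound a thrice-punctured $3$-sphere. Replacing $\sigma$ by $\sigma_1\cup\sigma_2$ therefore gives a system. It can be pushed off $\Sigma$, and it meets $\Sigma'$ in fewer circles. By induction there is a chain $\Sigma=\Sigma_0,\dots,\Sigma_q=\Sigma'$ of systems, consecutive ones disjoint. Put it in general position.

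I now make all the $\Sigma_i$ tidy at once by finger moves. Remove the centers one at a time, as in \ref{finger}. To remove the circle leaves, consider any page $P_\theta$. Its intersection with each $\Sigma_i$ consists of finitely many leaves and saddles. Mark a point on each leaf, and choose disjoint tethers which begin just beyond the marked points and are in general position with respect to all the $\Sigma_i$. Parallel copies of these tethers cross every circle leaf of every $\Sigma_i$ in all nearby pages. By compactness, the circle of pages is covered by finitely many intervals, each equipped with such a family of tethers. We may suppose that only consecutive intervals overlap.

We can arrange that the families on overlapping intervals are disjoint. Indeed, let $T$ and $T'$ be the two families, made transverse in a generic page of the overlap. If $t'\in T'$ meets $T$, let $t\in T$ be the last tether it meets before reaching the binding. Reroute $t$ from that point along the rest of $t'$. After a small push, the new family is disjoint from $T$, has fewer intersections with $T'$, and still crosses every circle leaf. Repeating this gives a sequence of families from $T$ to $T'$, consecutive ones disjoint. Assign them to successive short overlapping intervals of pages.

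Thus we have finitely many disjoint wedges, each swept out by a tether with its own point of the binding. Every circle leaf crosses one of them. Finger moves with tubes about these wedges make every $\Sigma_i$ tidy, and keep consecutive systems disjoint. Applied to a single system, this proves the first assertion.

If $\Sigma_0$ and $\Sigma_q$ were tidy to begin with, they have been changed only by finger moves of the transverse kind. Perform these one sheet at a time. Each move pushes one sphere across a ball which lies on one side of it and otherwise misses the system. So the system after the move can be pushed slightly off the system before it, and both are tidy. This joins the original $\Sigma_0$ and $\Sigma_q$ to the ends of the new chain.
\end{proof}

\begin{theorem}\label{canonical}
There are classes $\cl(A)\in\Fs(A)$, for all closable open books $A$, which are preserved by diffeomorphisms and Hopf plumbings, and such that $\cl(P,1)$ is the class of the empty word.
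\end{theorem}

\begin{proof}
By \ref{sphere} we may assume $n>0$. Let $C$ be a product neighborhood of a system, with tidy boundary; every tidy system has arbitrarily thin such neighborhoods. By \ref{local} there is a path $z$, supported in $\Int C$, from $\As$ to an open book $\As_z$ with a standard system $\Sigma\subset C$. Let $\cl(\As;C,z)$ be the transport of $\cl(\As_z,\Sigma)$ back along $z$.

Let $(C',z',\Sigma')$ be a second choice, and suppose first that $C\cap C'=\emptyset$. Performing both paths gives an open book $\As_{zz'}$ for which $\Sigma\cup\Sigma'$ is standard. By \ref{split}, transport along $z'$ takes $\cl(\As_z,\Sigma)$ to
\[
\cl(\As_{zz'},\Sigma)=\cl(\As_{zz'},\Sigma\cup\Sigma').
\]
Likewise, transport along $z$ takes $\cl(\As_{z'},\Sigma')$ to this class. By \ref{commute}, $\cl(\As;C,z)=\cl(\As;C',z')$.

In general, there are tidy systems just outside $C$ and just outside $C'$. Join them by a chain as in \ref{chain}, and apply the preceding paragraph to thin neighborhoods of its members. Hence $\cl(\As)=\cl(\As;C,z)$ is independent of all choices. In particular it is preserved by diffeomorphisms.

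Consider a Hopf plumbing along an arc $\alpha$. Finger moves along $\alpha$ turn any tidy system into one disjoint from $\alpha$. So we may take $C$ disjoint from the ball of the plumbing. By \ref{commute} and \ref{split}(1), the plumbing preserves $\cl$.

Finally, if the monodromy is trivial, arcs cutting the page into a disk sweep out a standard system. We may then take $z$ to be constant, and $\cl$ is the class of the empty word.
\end{proof}

\begin{remarks}\label{hopfrep}
(1) It follows that $\cl(Q,|k|)=[k]$ for every Hopf word $k$ on $Q$, over any smaller page. Conversely, if $A$ is closable, then $\cl(A)m=[k]$ for some Hopf word $m$ over the page of $A$ and some such $k$. This follows from (A), because $H^2(Y)$ is torsion-free, so that $A$ has the $\mathrm{spin}^c$ structure of an open book with trivial monodromy.
(2) Comparing two spheres through a chain of disjoint ones is a familiar device, used for instance in Hatcher's work on sphere systems and in Colin's on connected sums of contact manifolds. Lemma \ref{feet} is an analogue of the exchange move for closed braids.
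\end{remarks}

\section{Diagrams and handle decompositions; the classification}\label{s4}

A \emph{presentation} of a closed connected $\mathrm{spin}^c$ $4$-manifold $(X,\sc)$ is a handle decomposition with one $0$-handle and one $4$-handle. Let $Y$ be the boundary of the union of the $0$- and $1$-handles, $L\subset Y$ the framed attaching link of the $2$-handles, and $Z$ the cobordism which they form on $Y\times[0,1]$. The complement of $Z$ consists of two $1$-handlebodies, so $H^2(X)\to H^2(Z)$ is injective. By this and (E), the triple $(Y,L,\sc|Z)$ determines $(X,\sc)$. I identify presentations whose triples are diffeomorphic.

The $2$-handles are contractible and meet $Y$ in a tubular neighborhood $N(L)$. Hence
\begin{equation}\tag{$**$}\label{H2}
H^2(Z)\cong H^2(Z,\text{handles})\cong H^2(Y,N(L)).
\end{equation}

\begin{definition}
A \emph{diagram} is a triple $D=(P,\psi,v)$, where $v$ is a word of positive letters on $P$, and $(P,\psi)$ and $(P,\psi|v|)$ are both closable. Its \emph{relator class} is
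\[
R(D)=\pair{\cl(P,\psi)\,v}{\cl(P,\psi|v|)}.
\]
\end{definition}

A diagram gives a presentation. Here $Y$ is the manifold of $(P,\psi)$, and $L$ consists of the curves of $v$ in successive pages, framed by $-1$ relative to the pages. The $\mathrm{spin}^c$ structure comes from the almost complex structure of \ref{X}. On $Y\times[0,1]$ this is determined by the plane field of $(P,\psi)$, which is tangent to the pages along $L$. On the handles it is the standard structure of Legendrian surgery \cite[\S8.2, \S11.3]{GS}.

To \emph{plumb} a diagram, add a band with Hopf curve $a$, insert $a^\e$ at any place in $v=v_1v_2$, and move it to the front. The result is $(P+b,\ \psi\tau_a^\e,\ \tau_a^{-\e}(v_1)v_2)$.

\begin{lemma}\label{plumb}
Plumbing changes neither the presentation given by $D$ nor the class $R(D)$. The $\mathrm{spin}^c$ manifold of $R(D)$ is the one presented by $D$.
\end{lemma}

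\begin{proof}
The plumbing takes place in a ball of $Y$ which misses $L$, so the presentation is unchanged. Let $U=\cl(P,\psi)$ and $V=\cl(P,\psi|v|)$. We have $v_1a^\e v_2\sim v\tilde a^{\,\e}$, where $\tilde a=|v_2|^{-1}(a)$ is again a Hopf curve. By \ref{canonical}, the new relator class is
\[
\pair{Uv_1a^\e v_2}{V\tilde a^{\,\e}}=\pair{Uv\tilde a^{\,\e}}{V\tilde a^{\,\e}}=\pair{Uv}V .
\]
By \ref{hopfrep}(1), we may now plumb until $U=[k]$ for a Hopf word $k$, and then choose Hopf words $m,k'$ with $Vm=[k']$. Thus $R(D)$ is the class of $k\,v\,m\,k'^{-1}$. Its manifold consists of the $1$-handlebody given by $k$, the cobordism $Z$, a collar given by $m$, and the $1$-handlebody given by $k'$. The $\mathrm{spin}^c$ structures agree on $Z$.
\end{proof}

\begin{lemma}\label{every}
Every relator belongs to $R(D)$ for some diagram $D$.
\end{lemma}

\begin{proof}
Let $w$ be a relator on $P$. For each negative letter $c^{-1}$, choose a proper arc in $P$ which crosses $c$ once, and close it up with a new band to a Hopf curve $d$. Replace $c^{-1}$ by $d\,c^{-1}\sim(\tau_dc)^{-1}d$. Moving the inserted letters $d$ to the right shows that the new word is Hurwitz equivalent to $wm$, with $m$ a Hopf word over $P$. But $\tau_dc$ is also a Hopf curve for the new band. So moving the letters $(\tau_dc)^{-1}$ to the left gives a word $kv$, with $k$ a Hopf word over $P$ and $v$ positive.

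Let $P^+$ be the new page and $D=(P^+,|k|,v)$. Since $|k||v|=|m|$, \ref{hopfrep}(1) shows that $R(D)$ contains $kvm^{-1}\sim wmm^{-1}\sim w$.
\end{proof}

\begin{proposition}\label{unique}
Diagrams which give the same presentation have the same relator class.
\end{proposition}

\begin{proof}
First, plumbing can make the curves of $v$ disjoint and homologically independent. Treat the letters from left to right. Given the letter $c$, add a band $b$ with a Hopf curve $d$ which crosses $c$ once, as in \ref{every}. Plumb with the Hopf curve $a=\tau_c^{-1}(d)$, inserted just after $c$. By \eqref{braid} this replaces $c$ by $\tau_a^{-1}(c)=d$. Repeat, with $d$ in place of $c$ and the cocore of $b$ as the arc. The letter has now become the union of that cocore with the core of a second band. It is disjoint from the original page, and from the bands used for other letters, so later steps do not affect it. In the end each curve runs once over a band which the others avoid.

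Let $D,D'$ be two diagrams of this kind, with open books $\As,\As'$ on $Y$, the same framed link $L$, and the same $\mathrm{spin}^c$ structure on $Z$. In each, $L$ lies in one page. By (C) it is Legendrian for supported structures $\xi,\xi'$, with the same contact framing. After an isotopy preserving $L$, we may assume that $\xi=\xi'$ on $N(L)$.

The two almost complex structures on $Z$ then agree on the handles. Under \eqref{H2}, the primary difference of $\xi$ and $\xi'$ in $H^2(Y,N(L))$ corresponds to the difference of the two $\mathrm{spin}^c$ structures on $Z$, which is zero. So, up to homotopy relative to $N(L)$, the plane fields differ by an element of $\pi_3(S^2)$ in a ball.

As in \cite{GG}, add negative Hopf summands away from $L$, at least one to each open book, so as to cancel this element. By (B), $\xi$ and $\xi'$ are now isotopic relative to $N(L)$. By (C), further plumbings make the two diagrams diffeomorphic. By \ref{plumb}, none of these plumbings has changed $R(D)$ or $R(D')$.
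\end{proof}

\begin{lemma}\label{exist}
Every presentation is given by a diagram. If two presentations differ by a slide of $2$-handles, they are given by diagrams whose words differ by a Hurwitz move.
\end{lemma}

\begin{proof}
Let $G$ be a union of annuli with cores $L$, chosen so that the given framings are $-1$ relative to $G$. Give a neighborhood $N(G)$ a contact structure for which $L$ is Legendrian with ribbon $G$, and extend it to a plane field on $Y$. We can change the extension by any class in $H^2(Y,N(G))$. By \eqref{H2}, we can therefore make it induce $\sc$ on $Z$. By (B), we may take it to be a contact structure. By (C), there is a supporting open book $(P,\psi)$ with $G$ in a page. Let $v$ be the word formed by the cores. The Euler classes of $(P,\psi)$ and $(P,\psi|v|)$ are restrictions of $c_1(\sc)$ to boundaries of $1$-handlebodies, so they vanish. Thus $(P,\psi,v)$ is the required diagram.

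Suppose curves $c_1,c_2$ lie in consecutive pages and cross once. The Hurwitz move $c_1c_2\mapsto\tau_{c_1}(c_2)\,c_1$ slides the second handle over the first, along a short band at the crossing \cite[\S8.2]{GS}. Conversely, consider any slide of $L_2$ over $L_1$. A ball about its band is diffeomorphic to this local model. Inside the ball, bring the annuli about $L_1$ and $L_2$ to the same level, so that they are plumbed together. Let $G$ be the resulting surface, together with the other annuli. The cores are a basis of $H_1(G)$, so $H^2(Y,N(G))\to H^2(Y,N(L))$ is onto. The first paragraph applies, with a Legendrian graph in place of the link, and gives a diagram whose word begins $c_1c_2$.
\end{proof}

\begin{theorem}\label{main}
The assignment $w\mapsto(X(w),\sc(w))$ is a bijection from twist relators, modulo \emph{(H)}, \emph{(S)}, and \emph{(R)}, to closed connected oriented smooth $\mathrm{spin}^c$ $4$-manifolds, modulo diffeomorphism.
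\end{theorem}

\begin{corollary}\label{general}
The same is true of all relators, modulo \emph{(H)}, \emph{(S)}, and \emph{(U)}.
\end{corollary}

\begin{proof}[Proof of \ref{main} and \ref{general}]
The assignment is well defined by \ref{invariance}. By \ref{exist} and \ref{unique}, each presentation has a well-defined relator class $R(D)$. I claim that this depends only on $(X,\sc)$. By (E), it suffices to consider slides and births. Slides of $1$- and $3$-handles do not change the triple $(Y,L,\sc|Z)$. Slides of $2$-handles do not change $R(D)$, by \ref{exist}.

For births, write $R(D)=[kvmk'^{-1}]$ as in the proof of \ref{plumb}. Let $P'$ be the boundary connected sum of $P$ with an annulus, whose core $a$ is disjoint from all the other curves. The diagram
\[
D_1=(P',\psi,va)
\]
adds a cancelling pair of indices $(1,2)$. The core of a negative Hopf band is an unknot with page framing $+1$, so the diagram
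\[
D_2=(P',\psi\tau_a^{-1},va)
\]
adds a split $0$-framed unknot, that is, a cancelling pair of indices $(2,3)$. In both cases the $\mathrm{spin}^c$ structure restricts to the old one. The words $k,k'$ are still Hopf words, over pages enlarged by the annulus. So by \ref{hopfrep}(1),
\[
R(D_1)=[k\,va\,m\,(k'a)^{-1}],\qquad R(D_2)=[ka^{-1}\,va\,m\,k'^{-1}].
\]
Both equal $R(D)$, by (H) and (S). This proves the claim.

The resulting map from $\mathrm{spin}^c$ manifolds to classes of relators is a right inverse of $w\mapsto(X(w),\sc(w))$, by \ref{plumb}. It is surjective, by \ref{every}. This proves \ref{main}. The corollary follows from \ref{invariance} and \ref{reduce}.
\end{proof}

\section{Examples}\label{s5}

\begin{example}\label{lambda}
Let $\lambda(w)$ and $\rho(w)$ be the sums of Rudolph's invariants over the letters of a relator $w$ on $P$. On twist words they count the negative and the positive letters, respectively. They are unchanged by (H), and by (U) \cite{NR}. Each is increased by $1$ by (S). So \ref{general} implies that $\lambda(w)+\chi(P)$ and $\rho(w)+\chi(P)$ depend only on $(X,\sc)$. In fact
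\[
\lambda(w)+\chi(P)=-d,\qquad \rho(w)+\chi(P)=\chi(X)+d,
\]
where $d=\frac14\bigl(c_1(\sc)^2-2\chi(X)-3\sigma(X)\bigr)$ is the expected dimension of the Seiberg--Witten moduli space. The first equation is the known formula for the invariant $d_3$ of a plane field \cite{DGS,EF}, applied to the two fillings $W(P,w)$ and $P\times D^2$ of $(P,1)$. The second follows by counting handles.
\end{example}

\begin{example}
A fibered link $\Ks=(Q,\phi)$ gives the relator $(Q,\phi)(Q,\phi^{-1})$, whose manifold is $S^4$. Here $d=-1$. The second letter is the mirror image of the first, so $\lambda(w)=\lambda(\Ks)+\rho(\Ks)$ by \cite[4.4]{R}. Thus \ref{lambda} reads $\lambda(\Ks)+\rho(\Ks)=1-\chi(Q)=\mu(\Ks)$, which is Rudolph's splitting of the Milnor number.
\end{example}

\begin{example}
The lantern relation is a relator on the four-holed sphere, with four positive and three negative letters. Its manifold is simply connected, has Euler characteristic $3$, and contains a sphere of square $-4$. So its intersection form is $(-1)$. By \ref{lambda}, $d=-1$, that is, $c_1(\sc)^2=-1$.
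\end{example}

\begin{example}
Let $w=c_1^{\e_1}\cdots c_n^{\e_n}$ be a relator on $P$. Then $\pi_1(X(w))$ is the quotient of $\pi_1(P)$ by the $c_i$, and $\chi(X(w))=2\chi(P)+n$. So $X(w)$ is a homotopy sphere exactly when the $c_i$ normally generate $\pi_1(P)$ and $n=2b_1(P)$. A homotopy sphere has just one $\mathrm{spin}^c$ structure. By \ref{main}, \emph{the smooth $4$-dimensional Poincar\'e conjecture holds if and only if every such relator can be reduced by \emph{(H)}, \emph{(S)}, and \emph{(R)} to the empty word on the disk.}
\end{example}

\end{document}
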